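\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sk}{\operatorname{skew}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Self-testing almost all multiqubit states \\ with size-independent robustness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
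This paper concerns the certification of a typical $n$-qubit state, shared by $n$ separated players, when neither the source nor the measurement devices are trusted.

First, we show that the linear cross-entropy score in uniformly random Pauli bases defines a Bell inequality, with classical value $1$ and quantum value $2$ up to exponentially small terms. Any strategy that scores $2-\eps$ is within distance $C\sqrt{\eps+2^{-cn}}$ of the target state and of the Pauli measurements, up to local isometries and complex conjugation. The constants do not depend on $n$. This holds for almost all states, and for outputs of random circuits of linear depth.

Second, we turn this score into a nonlocal game with payoffs in $[0,1]$, for which the honest strategy is exactly optimal and the distance is at most $C\sqrt{\eps}$. Almost all states can therefore be self-tested in a number of rounds independent of $n$, with three questions and two answers per player. The best previous protocol needs $\mathrm{poly}(n)$ rounds, $n$ auxiliary players, and $2n-1$ auxiliary Bell pairs.
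\end{abstract}

\section{Introduction}

Let $\psi$ be a unit vector in $(\C^2)^{\otimes n}$, and let $D=2^n$. The data in this paper are the quadratic measurements
\begin{equation}\label{eq:f}
f(a|s)=D\,|\<a,s|\psi\>|^2,\qquad s\in\{1,2,3\}^n,\quad a\in\{\pm1\}^n,
\end{equation}
where $|a,s\>$ is the product vector whose $j$-th factor is a unit eigenvector of the Pauli matrix $\sigma_{s_j}$, with eigenvalue $a_j$. An experiment samples these data by sending a random question $s_j$ to the holder of qubit $j$, and collecting the answer $a_j$. We assume only that the $n$ players do not communicate. They may share any state, in any dimension, and measure it as they please. To conclude from their answers that they hold $\psi$ is called \emph{self-testing}.

We are concerned with large $n$, and with targets $\psi$ that have no special structure. The $6^n$ numbers (\ref{eq:f}) cannot then be estimated one by one, so an exact uniqueness theorem is not enough. One needs a single score, and an error bound in terms of its deficit $\eps$ from the optimum. The question is whether, for a typical state, such a bound can be \emph{independent of the number of players}.

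We prove that it can. For all but a fraction $2^{-n}$ of the states $\psi$, there is a game with payoffs in $[0,1]$ for which
\[
\text{distance to the honest strategy}\;\leq\;C\sqrt{\eps},
\]
with $C$ an absolute constant. The bound comes from the spectral gap of a Bell operator weighted by the data (\ref{eq:f}). The test has three further features.
\begin{itemize}
\item The honest players hold one qubit each and measure it in independent, uniformly random Pauli bases. No other entanglement is used.
\item The measurements are certified together with the state, for all players at once.
\item The target need not be Haar distributed. It can be the output of a random circuit of polynomial size.
\end{itemize}

\subsection{Physical context: benchmarking with untrusted devices}

Large random circuits are commonly benchmarked by the linear cross-entropy score, which is the mean of $D$ times the ideal probability of the observed outcome \cite{Arute}. In a single basis, this score estimates the fidelity only under assumptions on the noise \cite{Gao}. A device that always returns the likeliest outcome, for instance, beats the honest one. Theorem \ref{teo:xeb} says that no noise model is needed once the bases are chosen at random and the qubits are measured separately.

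The same issue arises in quantum networks, where the nodes belong to different parties. A useful test should tolerate a small constant probability that a round goes wrong, and its length should not grow with the network.

\subsection{Mathematical context and related work}

Self-testing goes back to Mayers and Yao \cite{MY}; see \cite{SB} for a survey. In the noiseless case it is available for all bipartite entangled pure states \cite{CGS}, for multipartite states with the help of a network \cite{network}, and for multiqubit states without such help \cite{BJ}; see also \cite{allpure} for general pure states. Robustness for multipartite states was raised as an open question in \cite{SCAA}.

Two recent papers are closest to this one. Liu, Huber, Du, Zhang, and Ma \cite{Liu} self-test almost all $n$-qubit states in $\mathrm{poly}(n,1/\eps)$ rounds, with inverse-polynomial noise tolerance. They use $n$ auxiliary players, $2n-1$ auxiliary Bell pairs, and Bell measurements. Cao, Zhang, Shi, and Zhao \cite{Cao} identify the scaling in $n$ as the central unresolved problem of multipartite self-testing, and obtain a size-independent bound for the GHZ state. To our knowledge, no size-independent bound was known for typical states, and not even a polynomial one without auxiliary entanglement.

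When the measurements are trusted, Huang, Preskill, and Soleimanifar \cite{HPS} certify almost all states from polynomially many single-qubit measurements. Constantly many copies are now known to suffice \cite{CLS}, and the range of tolerances for which they do is determined in \cite{CaoBai}. We show that constantly many copies still suffice when the measurements are not trusted.

Several of our tools are borrowed. The reduction of self-testing to a matrix inequality, uniform in the angles given by Jordan's lemma, is due to Kaniewski \cite{Kan}, and is also the method of \cite{Cao}. We get an error bound by pairing the unknown positive semidefinite matrix with a gapped, data-weighted operator that annihilates the target, as Demanet and Jugnon \cite{DJ} do with a graph Laplacian for interferometric data. The Neumann series that makes this certificate exact is in the manner of Cand\`es and Recht \cite{CR}. The iterated matrix Khintchine inequality is from \cite{HP}; see also \cite{BLNV}. The final isometry is that of Gowers and Hatami \cite{GH}. Approximate group relations were used for size-independent self-testing of many Bell pairs by Natarajan and Vidick \cite{NV}.

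\section{Mathematical results}

\subsection{The cross-entropy score}

We write $\sigma_0,\dots,\sigma_3$ for $I,X,Y,Z$. A \emph{strategy} consists of a unit vector $\Psi\in\cH_0\otimes\cH_1\otimes\dots\otimes\cH_n$ and Hermitian involutions $A_{j,1},A_{j,2},A_{j,3}$ on $\cH_j$, for $1\le j\le n$. The spaces are separable, and $\cH_0$ is an environment. As usual, mixed states and general measurements are covered by dilation. Put $A_{j,0}=I$, $A_s=\bigotimes_jA_{j,s_j}$, and $\sigma_s=\bigotimes_j\sigma_{s_j}$. The \emph{score} of the strategy for a real payoff $h(a|s)$ is
\[
\E_s\sum_a h(a|s)\,\Big\<\Psi,\bigotimes_j\frac{I+a_jA_{j,s_j}}{2}\,\Psi\Big\>,
\]
with $s$ uniform in $\{1,2,3\}^n$. The \emph{honest} strategy is $\Psi=\psi$, $A_{j,p}=\sigma_p$. A \emph{classical} strategy is a mixture of deterministic ones.

No score can detect a local change of basis, an unused register, or a global complex conjugation. The following notion of distance allows for these ambiguities in the standard way \cite{MM,SB}. A strategy is \emph{$\delta$-close to $\psi$} if there are isometries $V_j:\cH_j\to\C^2\otimes\C^2\otimes\cK_j$, and vectors $\xi_0,\xi_1\in\cH_0\otimes\bigotimes_j\cK_j$ with $\|\xi_0\|^2+\|\xi_1\|^2=1$, such that $V=\bigotimes_jV_j$ obeys
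\begin{equation}\label{eq:close}
\big\|\,VA_s\Psi-\sigma_s\psi\otimes|0^n\>\otimes\xi_0-\overline{\sigma_s\psi}\otimes|1^n\>\otimes\xi_1\big\|\leq\delta
\quad\text{for all } s\in\{0,1,2,3\}^n.
\end{equation}
The second qubit of each player is a flag that records the conjugation.

We call a random unit vector $\psi$ a \emph{$t$-design} if $\E(\psi\psi^*)^{\otimes t}$ is within $2^{-tn}$ of its Haar value in trace norm. A Haar vector is a $t$-design for all $t$. One-dimensional random circuits produce $t$-designs in depth $n\,\mathrm{poly}(t)$, for $t$ up to exponential in $n$ \cite{BHH,Haf}.

The simplest payoff is $f$ itself.

\begin{theorem}\label{teo:xeb}
There are absolute constants $C,c,t_0,n_0>0$ with the following property. Let $n\geq n_0$, let $\psi$ be a $t_0$-design, and take the payoff $f$ of (\ref{eq:f}). With probability at least $1-2^{-n}$,
\begin{enumerate}
\item the honest strategy scores at least $2-2^{-cn}$, every strategy scores at most $2+2^{-cn}$, and every classical strategy scores at most $1+2^{-cn}$;
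\item for all $\eps\geq0$, every strategy that scores at least $2-\eps$ is $C\sqrt{\eps+2^{-cn}}$-close to $\psi$.
\end{enumerate}
\end{theorem}

The theorems are proved in the appendix. The mechanism is as follows. The game is an average of games with two questions per player, in which a player's measurements are described by one angle $\theta_j$. For all angles at once, the Bell operator is close to
\[
I+\sum_Pw_\theta(P)\,P\,\Pi\,P,
\]
where $\Pi$ projects on the span of $\psi$ and its conjugate, and $P$ runs over Pauli strings of small weight. The planes $P\Pi P$ are nearly orthogonal, so the spectrum can be read off the weights. These are at most $\cos^2(\pi/8)$ for $P\neq I$, while $w_\theta(I)=\prod_j\cos^2(\theta_j/2)$. The first fact locates the state. The second controls the \emph{sum} of the $\theta_j^2$, rather than their mean, and this is why no factor $n$ appears.

\subsection{An exact self-test with bounded payoffs}

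The payoff $f$ is not bounded uniformly in $n$, and the honest strategy only nearly maximizes it. The main theorem removes both defects.

\begin{theorem}\label{teo:main}
There are absolute constants $C,t_0,n_0>0$ with the following property. Let $n\geq n_0$, and let $\psi$ be Haar distributed, or any $t_0n$-design. With probability at least $1-2^{-n}$, there is a payoff $F(a|s)\in[0,1]$ such that
\begin{enumerate}
\item the score $\omega_F$ of the honest strategy is the maximum over all strategies;
\item for all $\eps\geq0$, every strategy that scores at least $\omega_F-\eps$ is $C\sqrt{\eps}$-close to $\psi$.
\end{enumerate}
\end{theorem}

The payoff is an explicit saturating function of $f(a|s)$, plus an exponentially small correction; see (\ref{eq:F}). The square root cannot be improved.\footnote{Give the first honest player an extra qubit in the state $\chi=\sqrt{1-\eps}\,|0\>+\sqrt\eps\,|1\>$, and observables $\sigma_p\otimes Z$. The score drops by at most $\eps$. If this strategy is $\delta$-close, then (\ref{eq:close}) and lemma \ref{teo:typical}(b) give an operator $Q$ on the other players with $\|A_{1,1}\Psi-Q\Psi\|\leq3\delta$. Projecting the extra qubit on $\chi^\perp$ yields $3\delta\geq2\sqrt{\eps(1-\eps)}$.}

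\begin{corollary}\label{teo:rounds}
In the setting of theorem \ref{teo:main}, let $0<\eps,\gamma<1$. Play $N\geq8\eps^{-2}\log(1/\gamma)$ independent rounds with the same strategy, and accept if the mean payoff is at least $\omega_F-3\eps/4$. With probability at least $1-\gamma$, a strategy that is not $C\sqrt\eps$-close to $\psi$ is rejected, and a strategy that scores at least $\omega_F-\eps/2$ is accepted.
\end{corollary}
\begin{proof}
A wrong decision requires a one-sided deviation of $\eps/4$ from the mean. By Hoeffding's inequality, its probability is at most $e^{-N\eps^2/8}$.
\end{proof}

In particular, the test accepts devices that fail in an arbitrary way with probability $\eps/2$ in each round, whatever the value of $n$.

\section{Discussion}

For a typical multiqubit state and a fixed accuracy, distrust of the measurement devices costs only a constant factor in the number of copies. The experiment is ordinary measurement in random Pauli bases.

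The results have limits. We have not optimized the constants, and those of theorem \ref{teo:main} are large. The referee must compute amplitudes of $\psi$, as in any cross-entropy benchmark. The tolerance refers to the whole system, so independent noise on each qubit must have rate $O(1/n)$, as it must for the fidelity itself to stay high.

We do not know whether the theorems extend to local dimension three or more, where Jordan's lemma is not available; whether circuits of sublinear depth suffice; or whether the $\eps^{-2}$ rounds of corollary \ref{teo:rounds} can be reduced to $\eps^{-1}$.

\appendix
\section{Proofs}

Throughout, $n$ is large and $\|\cdot\|$ is the Euclidean or operator norm. A quantity is \emph{negligible} if it is $O(2^{-cn})$ for an absolute $c>0$, uniformly in the angles $\theta$ introduced below. We write $M\approx M'$ if $\|M-M'\|$ is negligible. An event is \emph{likely} if it has probability $1-O(8^{-n})$. We multiply $\psi$ by an independent uniform phase, which affects none of the statements. The weight $|P|$ of a Pauli string $P$ is its number of non-identity factors.

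\subsection{Proof of theorem \ref{teo:xeb}}\label{sec:proof1}

\paragraph{Reduction to two questions.}
For $o\in\{1,2,3\}^n$, the \emph{subgame} $o$ draws each $s_j$ uniformly among the two questions other than $o_j$. The score is the mean of the $3^n$ subgame scores.

Fix $o$. Choose $O\in SU(2)^{\otimes n}$ that conjugates the two remaining Pauli matrices of each player to $\sigma_\pm=(Z\pm X)/\sqrt2$, hence the omitted one to $\pm Y$. We call this the frame of $o$. In it we label the questions by $s\in\{\pm1\}^n$, we take the vectors $|a,s\>$ real, and we write $\psi$ for $O\psi$, which is again a design. Put
\[
U=[u_1,u_2]=\sqrt2\,[\operatorname{Re}\psi,\operatorname{Im}\psi]\in\R^{D\times2},
\]
let $\Pi$ be the projector on the range of $U$, and let $\Pi^\perp=I-\Pi$. Since $\overline O=Y^{\otimes n}OY^{\otimes n}$, we have, back in the original frame,
\begin{equation}\label{eq:plane}
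\operatorname{range}(O^*\Pi O)=\operatorname{span}\{\psi,\sigma_o\widetilde\psi\},\qquad\widetilde\psi=Y^{\otimes n}\overline\psi.
\end{equation}

Let
\[
\sigma_\pm(\vartheta)=\cos(\tfrac\pi4+\vartheta)Z\pm\sin(\tfrac\pi4+\vartheta)X=e^{\mp i\vartheta Y/2}\sigma_\pm e^{\pm i\vartheta Y/2}=\sigma_\pm e^{\pm i\vartheta Y}.
\]
Jordan's lemma, valid in any dimension \cite{Halmos}, says the following. For two Hermitian involutions $A_\pm$ on $\cH_j$, there are an isometry $J_j:\cH_j\to\C^2\otimes\cH_j'$ and a self-adjoint $\Theta_j$ on $\cH'_j$, with spectrum in $[-\pi/4,\pi/4]$, such that $J_jA_\pm=\sigma_\pm(\Theta_j)J_j$. The $\Theta_j$ commute. With $J=\bigotimes_jJ_j$, the subgame score for a payoff $h$ is thus $\<J\Psi,B_h(\Theta)J\Psi\>$, where for $\theta\in[-\pi/4,\pi/4]^n$
\begin{equation}\label{eq:bell}
B_h(\theta)=\E_s\,R_s^T\Big(\sum_ah(a|s)\,|a,s\>\<a,s|\Big)R_s,\qquad R_s=\bigotimes_je^{is_j\theta_jY/2}.
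\end{equation}
The matrices $R_s$ are real orthogonal. Put $r=\min(1,\|\theta\|)$. Our goal is a gap inequality
\begin{equation}\label{eq:gap}
\omega I-B_h(\theta)\succeq\tfrac18\big(r^2\,\Pi+\Pi^\perp\big)\qquad\text{for all }\theta\in[-\pi/4,\pi/4]^n.
\end{equation}

\paragraph{The Bell operator.}
For a $D\times D$ matrix $M$, let $f_M(a|s)=D\<a,s|M|a,s\>$ and $\cB_\theta(M)=B_{f_M}(\theta)$. Then $f=f_{UU^T/2}$, and $\cB_\theta(M^T)=\cB_\theta(M)$. The map $\cB_\theta$ is the tensor product of the one-qubit maps $M\mapsto\tr(M)I+\frac12\sum_\pm\tr(M\sigma_\pm)\sigma_\pm(\theta_j)$, that is,
\begin{equation}\label{eq:transfer}
I\mapsto2I,\quad X\mapsto(\cos\theta_j+\sin\theta_j)X,\quad Y\mapsto0,\quad Z\mapsto(\cos\theta_j-\sin\theta_j)Z.
\end{equation}
Checking on these four matrices, we find
\begin{equation}\label{eq:kraus}
\cB_\theta(M)=\sum_Pw_\theta(P)\,PMP.
\end{equation}
The sum is over all Pauli strings, and $w_\theta(P)$ is the product over $j$ of
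\[
\frac{1+\cos\theta_j}2,\quad\frac{1+\sin\theta_j}2,\quad\frac{1-\cos\theta_j}2,\quad\frac{1-\sin\theta_j}2\qquad\text{for }P_j=I,\ X,\ Y,\ Z.
\]
In particular
\begin{equation}\label{eq:weights}
0\leq w_\theta(P)\leq\lambda^{|P|},\quad\lambda=\cos^2\frac\pi8<0.854,\qquad w_\theta(I)=\kappa^2,\quad\kappa=\prod_j\cos\frac{\theta_j}2.
\end{equation}

\paragraph{Probabilistic estimates.}
Call a matrix function of $\theta$ \emph{admissible} if it is a trigonometric polynomial of degree at most $2$ in each $\theta_j/2$. In one variable, such a function and its derivatives are bounded linear combinations of its values at five fixed points of $[-\pi/4,\pi/4]$. Hence the first and second partial derivatives of a negligible admissible function are negligible.

The next lemma upgrades a weak estimate, for Haar vectors and fixed angles, to a strong one, for designs and all angles.

\begin{lemma}\label{teo:boost}
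Given $c,K,b>0$, there are $\delta=\delta(c,K)>0$ and $t_0=t_0(c,K,b)$ such that the following holds for large $n$ and $1\leq m\leq\delta n$. Let $\cF(\psi,\theta)$ be an admissible matrix function with at most $4^n$ rows and columns. Assume that its entries are polynomials in $\psi,\overline\psi$ of degree at most $m$, with coefficients of modulus at most $2^{bmn}$. If $\mathbb P(\|\cF\|>2^{-cn})\leq2^{-cn}$ for Haar $\psi$ and each fixed $\theta$, then every $t_0m$-design obeys
\[
\mathbb P\Big(\sup_\theta\|\cF\|>2^{-cn/4}\Big)\leq2^{-Kn}.
\]
\end{lemma}
\begin{proof}
Take a grid in $[-\pi/4,\pi/4]$ that contains the five points above. If its mesh is small enough in terms of $c$, the derivative bound shows that the supremum in one variable is at most $2^{c/4}$ times the maximum on the grid. We apply this to each variable in turn. The product grid has $2^{K'n}$ points, with $K'=K'(c)$. So it suffices to show, for fixed $\theta$, that $\|\cF\|>2^{-cn/2}$ has probability at most $2^{-(K+K')n}$.

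Let $q=\lceil(K+K'+3)/c\rceil$, and let $Q(\psi)\geq0$ be the sum of the values of $\tr[(\cF^*\cF)^q]$ at $\psi$ and at $-\psi$. Being even, $Q$ agrees on the sphere with a homogeneous polynomial of degree $2qm$. Gaussian hypercontractivity \cite{OD} gives $\|p\|_{L^4}\leq3^{d/2}\|p\|_{L^2}$ for polynomials of degree $d$, hence $\|p\|_{L^2}\leq3^d\|p\|_{L^1}$ by H\"older's inequality. For homogeneous $p$ the ratio $\|p\|_{L^2}/\|p\|_{L^1}$ is no larger on the sphere, because the radius of a Gaussian vector is independent of its direction. Now $Q\leq2\cdot4^n2^{-2qcn}$ outside an event of Haar probability at most $2^{1-cn}$. By Cauchy--Schwarz,
\[
\E Q\leq2\cdot4^n2^{-2qcn}+3^{2qm}\,2^{(1-cn)/2}\,\E Q.
\]
Choose $\delta$ with $9^{q\delta}\leq2^{c/4}$. Then $\E Q\leq4^{n+1}2^{-2qcn}$ for Haar $\psi$.

Passing to a $t_0m$-design with $t_0\geq q$ changes the mean of each monomial of $Q$ by at most $2^{-t_0mn}$. (Monomials of unequal degrees in $\psi$ and $\overline\psi$ have mean zero, because of the random phase.) The moduli of the coefficients of $Q$ sum to $2^{O((b+1)qmn)}$. For $t_0$ large we get $\E Q\leq2\cdot4^{n+1}2^{-2qcn}$, and Markov's inequality concludes.
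\end{proof}

Let $\cP$ be the set of Pauli strings of weight at most $k=\lfloor c_0n\rfloor$, where the absolute constant $c_0>0$ is small enough that $|\cP|\leq2^{n/32}$. Split the players once and for all into four \emph{groups} of size at most $\lceil n/4\rceil$.

\begin{lemma}\label{teo:typical}
If $\psi$ is a design of large enough constant order, the following are likely.
\begin{itemize}
\item[(a)] $\|U^TU-I\|\leq2^{-n/16}$, and $\|U^TPU\|\leq2^{-n/16}$ for all Pauli strings $P\neq I$. Consequently the matrix $W=[PU]_{P\in\cP}$ obeys $W^*W\approx I$.
\item[(b)] For every unitary $Q$ on the qubits of one group, there is an operator $Q'$ on the other qubits with $\|Q'\|\leq2$ and $Q\Pi=Q'\Pi$.
\item[(c)] For all real $2\times2$ matrices $N$ with $\|N\|\leq1$,
\[
\cB_\theta(UNU^T)\approx\tr(N)\,I+\sum_{P\in\cP}w_\theta(P)\,PU(N+N^T)U^TP.
\]
\end{itemize}
\end{lemma}
\begin{proof}
(a) For Haar $\psi$, the entries of these $2\times2$ matrices have second moment $O(1/D)$. Apply Chebyshev's inequality, then lemma \ref{teo:boost} with $c=1/4$ and $K=5$, then a union bound over $P$. It follows that $\|W^*W-I\|\leq|\cP|2^{-n/16}$.

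(b) Let $S$ be the group. Let $\Xi$ be the matrix with columns $2^{|S|/2}(\<x|\otimes I)u_l$, for $x\in\{0,1\}^S$ and $l=1,2$. For Haar $\psi$, each entry of $\Xi^T\Xi-I$ has second moment $O(2^{|S|-n})$. The squared Frobenius norm thus has mean $O(2^{3|S|-n})=O(2^{-n/4})$. By Markov's inequality and lemma \ref{teo:boost}, it is likely that $\Xi^T\Xi\approx I$. Take $Q'=\Xi(Q^T\otimes I_2)(\Xi^T\Xi)^{-1}\Xi^T$.

(c) Fix $\theta$, and define
\[
\cT(M)=\cB_\theta(M)-\tr(M)I-\sum_{P\in\cP}w_\theta(P)\,P(M+M^T)P.
\]
Since $\cT(M^T)=\cT(M)$, the matrices $C_{xy}=\cT(|x\>\<y|)$ are real symmetric, and $C_{xy}=C_{yx}$. The matrix Khintchine inequality \cite[Theorem 4.1.1]{Tropp} states that, for $d_1\times d_2$ matrices $M_x$ and independent standard Gaussians $g_x$,
\[
\E\Big\|\sum_xg_xM_x\Big\|\leq\sqrt{2\log(d_1+d_2)}\;\max\Big(\Big\|\sum_xM_xM_x^*\Big\|,\Big\|\sum_xM_x^*M_x\Big\|\Big)^{1/2}.
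\]
The last factor is the larger of the norms of the block row and the block column formed by the $M_x$. Let $g,g'$ be independent standard Gaussian vectors in $\R^D$. We apply the inequality in $g$, and then in $g'$ to this block row and block column, to get
\begin{equation}\label{eq:nck}
\E\|\cT(gg'^T)\|\leq O(n)\,\max\Big(\Big\|\sum_{x,y}C_{xy}^2\Big\|^{1/2},\ \Big\|\sum_{x,y}|x\>\<y|\otimes C_{xy}\Big\|\Big).
\end{equation}

For the first term, note that $\cT(P)=\mu_PP$ for every Pauli string $P$. Changing to the orthonormal basis $P/\sqrt D$ gives $\sum C_{xy}^2=D^{-1}\sum_P\mu_P^2\,I$. By (\ref{eq:transfer}), the squared eigenvalues of $\cB_\theta$ sum to $6^n$. The term $\tr(M)I$ cancels the eigenvalue at $P=I$, and the last term of $\cT$ has eigenvalues at most $2|\cP|$ in modulus. The first term in (\ref{eq:nck}) is therefore at most
\[
D^{-1/2}\big(6^{n/2}+2|\cP|D\big)=D\big((3/4)^{n/2}+2|\cP|D^{-1/2}\big).
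\]
For the second term, let $v_P=\sum_x|x\>\otimes P|x\>$. These vectors are orthogonal, with squared norm $D$. By (\ref{eq:kraus}), the matrix in question is
\[
\sum_{P\notin\cP}w_\theta(P)\,v_Pv_P^*-I\otimes I-\sum_{P\in\cP}w_\theta(P)\,(I\otimes P)\,\mathrm{SWAP}\,(I\otimes P),
\]
of norm at most $D\lambda^k+1+|\cP|$. Hence $D^{-1}\E\|\cT(gg'^T)\|$ is negligible.

The same is true of $D^{-1}\E\|\cT(gg^T)\|$. Indeed $\E\cT(gg^T)=\cT(I)$ has norm at most $2|\cP|$, and Jensen's inequality gives
\[
\E\|\cT(gg^T)-\cT(I)\|\leq\E\|\cT(gg^T-g'g'^T)\|=\E\|\cT((g+g')(g-g')^T)\|=2\,\E\|\cT(gg'^T)\|.
\]
For Haar $\psi$ we may take $U=\sqrt2\,[g,g']/(\|g\|^2+\|g'\|^2)^{1/2}$, and the denominator exceeds $\sqrt D$ with probability $1-O(1/D)$. By Markov's inequality, each $\cT(u_iu_l^T)$ satisfies the hypothesis of lemma \ref{teo:boost}. Part (c) follows, because $\tr(UNU^T)\approx\tr N$.
\end{proof}

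\paragraph{The gap.}
By a union bound, lemma \ref{teo:typical} holds in the original frame and in all $3^n$ rotated frames, except with probability $O((3/8)^n)$. Assume that it does. Parts (a) and (c) give
\begin{equation}\label{eq:model}
B_f(\theta)\approx B^0(\theta):=I+\kappa^2\,\Pi+\Pi^\perp\Big(\sum_{P\in\cP\setminus\{I\}}w_\theta(P)\,PUU^TP\Big)\Pi^\perp.
\end{equation}
The sum has norm at most $\lambda\|W\|^2$, by (\ref{eq:weights}). Also $1-\kappa^2\geq1-e^{-\|\theta\|^2/4}\geq0.22\,r^2$. Thus
\begin{equation}\label{eq:modelgap}
2I-B^0(\theta)\succeq(1-\kappa^2)\,\Pi+0.145\,\Pi^\perp\succeq0.22\,r^2\,\Pi+0.145\,\Pi^\perp.
\end{equation}
So (\ref{eq:gap}) holds for $h=f$ and $\omega=2+\eta$, with $\eta$ negligible. This bounds all scores. The honest score in a subgame is $\<\psi,B_f(0)\psi\>\approx2$. A deterministic strategy has $\theta_j=\pm\pi/4$ for all $j$, so that $w_\theta(P)\leq\lambda^n$ for all $P$, and $B_f(\theta)\approx I$. This proves part 1 of the theorem. Part 2 follows from the next lemma, with $\eps+\eta$ in place of $\eps$.

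\begin{lemma}\label{teo:round}
Assume that lemma \ref{teo:typical}(a,b) holds in the original frame and in all rotated frames. Assume that each subgame carries a payoff obeying (\ref{eq:gap}), with the same $\omega$. Then every strategy whose mean subgame score is at least $\omega-\eps$ is $O(\sqrt\eps)$-close to $\psi$.
\end{lemma}
\begin{proof}
We work in the original frame, and write $v\doteq v'$ if $\|v-v'\|=O(\sqrt\eps)$ with an absolute constant. Let $o+p$ denote addition of $p$ to every coordinate, modulo $3$. No subgame score exceeds $\omega$, so there is an $o$ for which the subgames $o+1,o+2,o+3$ all score at least $\omega-3\eps$. For $p\in\{1,2,3\}$ and $x\in\{0,1\}^n$, define the strings
\[
A_p^x=\bigotimes_j(A_{j,o_j+p})^{x_j},\qquad\tau_p^x=\bigotimes_j(\sigma_{o_j+p})^{x_j}.
\]

\emph{Step 1: one subgame.} Let $\{p,q,\ell\}=\{1,2,3\}$, and let $O,\Pi,J,\Theta$ belong to the subgame $o+\ell$. Put $\pi(M)=OMO^*\otimes I$ and $\Pi_\ell=O^*\Pi O$. Pairing (\ref{eq:gap}) with the state $J\Psi$ gives
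\[
\|\Pi^\perp J\Psi\|^2+\|r(\Theta)\,\Pi J\Psi\|^2\leq24\eps.
\]
At angles $\theta$, the product $A_p^xA_q^y$ is represented by its value at $\theta=0$, times $e^{iH}$ on the right. Here $H=\sum_jm_j\theta_jY_j$ with $|m_j|\leq2$. For a unit vector $v$ in the range of $\Pi$, the Gram matrix of the vectors $Y_jv$ is $\approx I$ by lemma \ref{teo:typical}(a). Hence $\|(e^{iH}-I)v\|\leq\min(2,\|Hv\|)\leq4r$. It follows that, for all $x,y$,
\begin{equation}\label{eq:R1}
\pi(\Pi_\ell)J\Psi\doteq J\Psi,\qquad JA_p^xA_q^y\Psi\doteq\pi(\tau_p^x\tau_q^y)J\Psi.
\end{equation}
The same holds with $p$ and $q$ exchanged, so
\begin{equation}\label{eq:R2}
A_p^xA_q^y\Psi\doteq(-1)^{x\cdot y}A_q^yA_p^x\Psi.
\end{equation}
If $x$ is supported in a group $S$, then lemma \ref{teo:typical}(b) with $Q=O\tau_p^xO^*$, together with (\ref{eq:R1}), gives
\begin{equation}\label{eq:R3}
A_p^x\Psi\doteq J^*Q'J\,\Psi.
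\end{equation}
The operator $J^*Q'J$ has norm at most $2$, and acts only on the players outside $S$.

\emph{Step 2: products of strings.} We claim that (\ref{eq:R2}) remains true with $G\Psi$ in place of $\Psi$, where $G$ is any product of at most three strings $A_{p'}^{x'}$. Let $K=(-1)^{x\cdot y}(A_p^xA_q^y)^2$, so that the claim reads $KG\Psi\doteq G\Psi$. Factor the unitaries $K$ and $G$ over the four groups, as $\prod_SK_S$ and $\prod_SG_S$. Then
\[
\|(K-I)G\Psi\|\leq\sum_S\|(K_S-I)G_S\Psi\|.
\]
At most three uses of (\ref{eq:R3}) give $G_S\Psi\doteq Q''\Psi$, where $\|Q''\|\leq8$ and $Q''$ acts outside $S$. Hence $(K_S-I)G_S\Psi\doteq Q''(K_S-I)\Psi\doteq0$, by (\ref{eq:R2}) for the restrictions of $x,y$ to $S$. This proves the claim.

\emph{Step 3: the isometry.} In the algebra $M_2\oplus M_2$ of pairs of $2\times2$ matrices, let $e_{j,p}=\sigma_{o_j+p}\oplus(-\sigma_{o_j+p})$. Define the strings $e_p^x$ as above. For $\alpha=(x,y,z)\in\{0,1\}^{3n}$, put
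\[
e(\alpha)=e_1^xe_2^ye_3^z,\qquad A(\alpha)=A_1^xA_2^yA_3^z.
\]
Three exchanges of adjacent strings give $e(\alpha)e(\alpha')=\chi(\alpha,\alpha')e(\alpha+\alpha')$, with a sign $\chi$ and addition modulo $2$. By step 2, the same exchanges give $A(\alpha)A(\alpha')\Psi\doteq\chi(\alpha,\alpha')A(\alpha+\alpha')\Psi$.

Regard $(M_2\oplus M_2)^{\otimes n}$ as a Hilbert space for the normalized trace. The $e(\alpha)^*$ form an orthonormal basis of it. So
\[
Vv=8^{-n/2}\sum_\alpha e(\alpha)^*\otimes A(\alpha)v
\]
defines a tensor product of $n$ local isometries. Let $e(\alpha')$ act by left multiplication. Since $e(\alpha')e(\alpha+\alpha')^*=\chi(\alpha,\alpha')e(\alpha)^*$, we get
\begin{equation}\label{eq:R4}
e(\alpha')V\Psi=8^{-n/2}\sum_\alpha e(\alpha)^*\otimes\chi(\alpha,\alpha')A(\alpha+\alpha')\Psi\doteq VA(\alpha')\Psi\qquad\text{for all }\alpha'.
\end{equation}
Identify $M_2\oplus M_2$ with $\C^2\otimes\C^2\otimes\C^2$, where the factors index the row, the summand, and the column. Then $e_{j,p}$ acts as $\sigma_{o_j+p}\otimes Z\otimes I$. The first factor is the extracted qubit, and the second is the flag.

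\emph{Step 4: the state.} Return to the notation of step 1, with $p<q$. The formula $\pi'(\tau_p^x\tau_q^y)=e_p^xe_q^y$ defines a $*$-representation of the $D\times D$ matrices. With $P=\tau_p^x\tau_q^y$ for uniform $x,y$, the contraction $\widehat V=\E_P\,\pi'(P)^*VJ^*\pi(P)$ obeys $\widehat V\pi(M)=\pi'(M)\widehat V$ for all $M$. By (\ref{eq:R1}) and (\ref{eq:R4}), $\widehat VJ\Psi\doteq V\Psi$. Therefore
\begin{equation}\label{eq:R5}
\pi'(\Pi_\ell)V\Psi\doteq\widehat V\pi(\Pi_\ell)J\Psi\doteq V\Psi.
\end{equation}

On the subspace where the flags equal $b\in\{0,1\}^n$, we have $\pi'(M)=\tau_\ell^bM\tau_\ell^b$. By (\ref{eq:plane}), $\pi'(\Pi_\ell)$ projects there on the span of $\tau_\ell^b\psi$ and $\tau_\ell^{1^n-b}\widetilde\psi$. Take $\ell=1$ and $\ell=2$. By lemma \ref{teo:typical}(a) in the original frame, the four vectors
\[
\tau_1^b\psi,\qquad\tau_2^b\psi,\qquad\tau_1^{1^n-b}\widetilde\psi,\qquad\tau_2^{1^n-b}\widetilde\psi
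\]
have negligible inner products, with two exceptions. The first two coincide if $b=0^n$, and the last two coincide if $b=1^n$. Let $\Lambda$ be the projector on the span of $\psi\otimes|0^n\>$ and $\widetilde\psi\otimes|1^n\>$. It follows that the sum of the two projectors $I-\pi'(\Pi_\ell)$ is at least $\frac12(I-\Lambda)$. By (\ref{eq:R5}),
\[
V\Psi\doteq\Lambda V\Psi=\psi\otimes|0^n\>\otimes\xi_0+\widetilde\psi\otimes|1^n\>\otimes\xi_1,
\]
and we may normalize $(\xi_0,\xi_1)$ at the cost of another $O(\sqrt\eps)$.

Finally, let each player apply $Y$ to the extracted qubit when the flag is $1$. On that branch $\widetilde\psi$ becomes $\overline\psi$, and $-\sigma_p$ becomes $\overline{\sigma_p}$. Every $A_s$ is of the form $A(\alpha')$, so (\ref{eq:R4}) gives (\ref{eq:close}).
\end{proof}

\subsection{Proof of theorem \ref{teo:main}}

We keep the notation of section \ref{sec:proof1}, and work in the frame of one subgame. We construct a bounded payoff that obeys (\ref{eq:gap}), with $\omega$ equal to the honest score and the same for all subgames.

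\paragraph{Saturating the payoff.}
Let $L\geq300$ be a constant, let $m=\lceil20n/L\rceil$, and put
\[
\phi(x)=L\Big(1-\Big(1-\frac{x}{Lm}\Big)^m\Big),\qquad\rho(x)=x-\phi(x).
\]
We will apply lemma \ref{teo:boost} twice, to polynomials of degree $2m+O(1)$ with coefficients of size $2^{O(mn)}$. In both cases the parameters $c$ and $K$ do not depend on $L$. We fix $L$ so large that the degrees are below $\delta(c,K)n$. This is why a design of order $O(n)$ is needed.

On $[0,Lm]$ we have $0\leq\phi\leq L$, $0\leq\rho'\leq1$, and $0\leq\rho(x)\leq x^2/(2L)$. Let $\rho_0$ equal $\rho$ on this interval and $x-L$ beyond it. It obeys the same bounds as $\rho$, on all of $[0,\infty)$. Put
\[
\beta=\int_0^\infty x\rho_0(x)e^{-x}\,dx\leq\frac3L\leq0.01,\qquad\omega=2-\beta.
\]
For a Haar vector $\E f(a|s)^n\leq n!$, and for our design $\E f(a|s)^n\leq n!+1\leq n^n$. By Markov's inequality and a union bound over the $6^n$ pairs in (\ref{eq:f}),
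\begin{equation}\label{eq:maxf}
\max_{a,s}f(a|s)\leq20n\leq Lm
\end{equation}
except with probability $0.3^n$. On this event $0\leq\phi(f)\leq L$ and $\rho(f)=\rho_0(f)\geq0$.

Let $\Delta_s=\sum_a\rho(f(a|s))\,|a,s\>\<a,s|$ and $G(\theta)=\E_sR_s^T\Delta_s$.

\begin{lemma}\label{teo:tail}
It is likely that $G(\theta)U\approx\beta\kappa\,U$.
\end{lemma}
\begin{proof}
We have $\E_sR_s=\kappa I$, and all matrices involved are real. By lemma \ref{teo:boost}, it suffices to show for Haar $\psi$ and fixed $\theta$ that $\E_sR_s^T(\Delta_s-\beta I)\psi$ is negligible, except with negligible probability. By (\ref{eq:maxf}) we may replace $\rho$ by $\rho_0$.

Write $\psi=g/\|g\|$, where $g$ has independent standard complex Gaussian entries. Put $g_{a,s}=\<a,s|g\>$, $\nu=\sqrt D/\|g\|$, and $\zeta(z)=(\rho_0(|z|^2)-\beta)z$. The vector to be bounded is
\[
v(\nu)=D^{-1/2}\,\E_s\sum_a\zeta(\nu g_{a,s})\,R_s^T|a,s\>.
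\]
For $\nu\leq2$ we have $|\zeta(\nu z)-\zeta(z)|\leq O(|\nu-1|)(|z|+|z|^3)$. Except with probability $O(D^{-1/4})$, we have $|\nu-1|\leq D^{-1/4}$, and the mean of $(|g_{a,s}|+|g_{a,s}|^3)^2$ over $(a,s)$ is at most $D^{1/4}$. In that case $\|v(\nu)-v(1)\|=O(D^{-1/8})$.

The function $\zeta$ is odd, has Gaussian $L^2$ norm $O(1)$, and is orthogonal to $z$ and $\overline z$, by the choice of $\beta$ and rotation invariance. So its Hermite expansion starts in degree $3$. The variables $g_{a,s}$ and $g_{a',s'}$ have the real correlation $\gamma=\<a,s|a',s'\>$. Under such a correlation, a Hermite component of degree $d$ contributes $\gamma^d$ times its squared norm to the covariance \cite{OD}. Hence the covariance of $\zeta(g_{a,s})$ and $\zeta(g_{a',s'})$ is $O(|\gamma|^3)$. Moreover $\gamma^2\leq2^{-d(s,s')}$, where $d(s,s')$ is the Hamming distance. Thus
\[
\E\|v(1)\|^2\leq O(1)\,\E_{s,s'}\,2^{-d(s,s')}\,\frac1D\sum_{a,a'}|\<a,s|R_sR_{s'}^T|a',s'\>|\,|\<a,s|a',s'\>|=O\big((3/4)^n\big).
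\]
The last step is Cauchy--Schwarz, applied to the entries of two orthogonal matrices. None of these bounds depends on $L$.
\end{proof}

Assume from now on (\ref{eq:maxf}) and the conclusions of lemmas \ref{teo:typical} and \ref{teo:tail}. Since $\Delta_s\succeq0$, we may expand $\E_s(R_s-\Pi)^T\Delta_s(R_s-\Pi)\succeq0$ to obtain
\begin{equation}\label{eq:minorant}
B_{\rho(f)}(\theta)\succeq\underline B(\theta):=G(\theta)\Pi+\Pi G(\theta)^T-\Pi G(0)\Pi\approx\beta(2\kappa-1)\Pi.
\end{equation}
Write $\partial_j$ for $\partial/\partial\theta_j$ at $\theta=0$. By (\ref{eq:bell}), the minorant is tangent to $B_{\rho(f)}$, in the sense that
\begin{equation}\label{eq:tangent}
\underline B(0)\Pi=B_{\rho(f)}(0)\Pi,\qquad\Pi(\partial_j\underline B)\Pi=\Pi(\partial_jB_{\rho(f)})\Pi.
\end{equation}
Now $B_{\phi(f)}=B_f-B_{\rho(f)}$ and $\partial_j\kappa=0$. So (\ref{eq:model}), (\ref{eq:minorant}) and (\ref{eq:tangent}) show that the defects
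\[
d_0=\omega U-B_{\phi(f)}(0)U,\qquad d_j=-U^T(\partial_jB_{\phi(f)})U\quad(1\leq j\leq n)
\]
are negligible.

\paragraph{Removing the defects.}
For the honest strategy to be exactly optimal, the defects must vanish. A very small change of payoff achieves this.

\begin{lemma}\label{teo:correct}
Outside a further event of probability $O(8^{-n})$, there is a payoff $h$, with $\max_{a,s}|h(a|s)|$ negligible, such that
\begin{equation}\label{eq:exact}
B_{\phi(f)+h}(0)\,U=\omega U,\qquad U^T(\partial_jB_{\phi(f)+h})U=0\quad(1\leq j\leq n).
\end{equation}
\end{lemma}
\begin{proof}
Consider tuples $z=(H,N_1,\dots,N_n)$, with $H\in\R^{D\times2}$ and $N_j$ real symmetric $2\times2$ matrices, under the Euclidean norm. The defects form such a tuple $d$. We look for $h=f_{M(z)}$, where
\[
M(z)=\tfrac12(UH^T+HU^T)+\tfrac12\sum_j\big(X_jUN_jU^TX_j-Z_jUN_jU^TZ_j\big).
\]
With $\sk(C)=(C-C^T)/2$, define a linear map on tuples by
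\[
\cL z=\Big(\cB_0(M(z))U+U\sk(U^TH),\ \big(U^T\partial_j\cB_\theta(M(z))\,U\big)_{1\le j\le n}\Big).
\]
It suffices to solve $\cL z=d$. Indeed, the first component of this equation reads $B_{\phi(f)+h}(0)U+U\sk(U^TH)=\omega U$. It implies that $U^TU\sk(U^TH)$ is symmetric, hence orthogonal to $\sk(U^TH)$. Since $U^TU$ is positive definite, $\sk(U^TH)=0$, and (\ref{eq:exact}) follows.

\emph{Step 1: the map $\cL$ is nearly block diagonal.} By (\ref{eq:kraus}), $\cB_\theta$ is self-adjoint and commutes with conjugation by Pauli strings. So lemma \ref{teo:typical}(a,c) gives, for $Q\in\cP$ and symmetric $N$ with $\|N\|\leq1$,
\begin{equation}\label{eq:QN}
\cB_\theta(QUNU^TQ)\,U\approx\tr(N)\,U+2w_\theta(Q)\,UN.
\end{equation}
The function $w_\theta(X_j)-w_\theta(Z_j)=\sin\theta_j\prod_{i\neq j}\cos^2(\theta_i/2)$ vanishes at $0$, and its gradient there is the $j$-th unit vector. Hence $\cL$ is $\approx$ the identity on tuples with $H=0$.

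Now let $z=(H,0,\dots,0)$ with $\|z\|\leq1$. By self-adjointness,
\[
\tr\big(NU^T\cB_\theta(M(z))U\big)=\tr\big(H^T\cB_\theta(UNU^T)U\big).
\]
By (\ref{eq:QN}) with $Q=I$, and $\partial_jw_\theta(I)=0$, the last $n$ components of $\cL z$ are negligible. For the first component, observe that
\[
v_1^T\cB_0(v_2v_3^T)v_4=D\,\E_s\sum_a\prod_{i=1}^4\<a,s|v_i\>
\]
is symmetric in the four real vectors $v_i$. If $H_1,H_2$ are the columns of $H$, then column $l$ of $\cB_0(M(z))U$ is therefore $\sum_i\cB_0(u_iu_l^T)H_i$. Let $\cP_0$ consist of the strings in $\cP$ with no factor $Y$. On $\cP$, the weight $w_0(P)$ is $2^{-|P|}$ for $P\in\cP_0$ and zero otherwise. Lemma \ref{teo:typical}(c) gives
\[
\cB_0(M(z))U\approx H+\sum_{P\in\cP_0}2^{-|P|}\,PU\big(C_P^T+\tr(C_P)I\big),\qquad C_P=U^TPH.
\]

\emph{Step 2: an approximate inverse.} Let $\cW$ map a family $(C_P)_{P\in\cP_0}$ of real $2\times2$ matrices to $\sum_PPUC_P$. Then $\cW^*\cW\approx I$, by lemma \ref{teo:typical}(a). Let $\Gamma$ act on the block $P$ by $C\mapsto2^{-|P|}(C^T+\tr(C)I)$, plus $\sk(C)$ if $P=I$. Step 1 says that
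\[
\cL\approx(I+\cW\Gamma\cW^*)\oplus I.
\]
The map $\Gamma$ is symmetric. Its eigenvalues are $3,1,0$ on the block $P=I$, and $2^{-|P|}$ times $3,1,-1$ on the other blocks. So $I+\Gamma$ has spectrum in $[1/2,4]$. Put
\[
\cR=\big(I+\cW((I+\Gamma)^{-1}-I)\cW^*\big)\oplus I.
\]
Then $\|\cR\|=O(1)$ and $\cL\cR\approx I$. Therefore
\[
z=\cR\sum_{i\geq0}(I-\cL\cR)^i\,d
\]
solves $\cL z=d$, and has negligible norm.

\emph{Step 3: the payoff is uniformly small.} Split $z=z'+z''$, where $z'$ collects the first $i_0$ terms of the series. For a constant $i_0$ that does not depend on $L$, we have $\|z''\|\leq D^{-2}$. The trace norm obeys $\|M(z)\|_1=O(\sqrt n)\|z\|$, so $f_{M(z'')}$ is uniformly negligible.

The remaining part $h'=f_{M(z')}$ is defined for every $\psi$. Each $h'(a|s)$ is a polynomial in $\psi,\overline\psi$ of degree $2m+O(1)$. For every $s$,
\begin{equation}\label{eq:avg}
\frac1D\sum_a|h'(a|s)|\leq\|M(z')\|_1.
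\end{equation}
Let $\psi$ be Haar distributed. By what precedes, the right-hand side is at most a negligible $\eta$, except with negligible probability.

We claim that the law of $h'(a|s)$ does not depend on $a$. Let $\Omega=\bigotimes_j(iY)^{x_j}$, with $x\in\{0,1\}^n$. This matrix is real orthogonal. It commutes with each $R_s$, and with each Pauli string up to sign. It maps $|a,s\>$ to $\pm|a',s\>$, where $a_j'=(-1)^{x_j}a_j$. Replace $\psi$ by $\Omega\psi$. Then $U$ and $d_0$ are multiplied by $\Omega$, the other $d_j$ are unchanged, and $\cL,\cR$ are conjugated by the map $H\mapsto\Omega H$. So $M(z')$ becomes $\Omega M(z')\Omega^T$, and $h'(a|s)$ becomes $h'(a'|s)$. The claim follows from the invariance of Haar measure.

By the claim, (\ref{eq:avg}), and Markov's inequality, each fixed $(a,s)$ has $|h'(a|s)|\leq\sqrt\eta$ except with negligible Haar probability. Lemma \ref{teo:boost} with $K=5$, and a union bound over the $4^n$ pairs $(a,s)$ of the subgame, complete the proof.
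\end{proof}

\paragraph{The exact gap.}
Put
\[
B^\beta=B^0-\beta(2\kappa-1)\Pi,\qquad E=B_f-\underline B+B_h-B^\beta.
\]
By (\ref{eq:minorant}), $B_{\phi(f)+h}\preceq B^\beta+E$. Since $1-\kappa\leq1-\kappa^2$ and $\beta\leq0.01$, inequality (\ref{eq:modelgap}) gives
\[
\omega I-B^\beta\succeq\big(1-\kappa^2-2\beta(1-\kappa)\big)\Pi+(0.145-\beta)\,\Pi^\perp\succeq0.13\,\big(r^2\,\Pi+\Pi^\perp\big).
\]
The function $E$ is admissible. It is negligible, by (\ref{eq:model}), (\ref{eq:minorant}), and $\|B_h\|\leq\max|h|$. By (\ref{eq:tangent}) and (\ref{eq:exact}), it obeys
\[
E(0)\Pi=0,\qquad\Pi(\partial_jE)\Pi=0
\]
exactly. Its first and second derivatives are negligible, and remain so after multiplication by $n$. Taylor's formula thus gives a negligible $\eta$ such that
\[
\|E(\theta)\|\leq\eta,\qquad\|E(\theta)\Pi\|\leq\eta r,\qquad\|\Pi E(\theta)\Pi\|\leq\eta r^2.
\]
For every vector $v$ we get $|\<v,Ev\>|\leq\eta(r\|\Pi v\|+\|\Pi^\perp v\|)^2$, so $E\preceq2\eta(r^2\Pi+\Pi^\perp)$. Hence (\ref{eq:gap}) holds for the payoff $\phi(f)+h$, with $\omega=2-\beta$. By (\ref{eq:exact}), the honest strategy scores exactly $\omega$.

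\paragraph{Assembling the game.}
The construction succeeds in all $3^n$ subgames, except with probability $O((3/8)^n)+0.3^n\leq2^{-n}$. Call $h_o$ the correction of the subgame $o$. For $s\in\{1,2,3\}^n$, define
\begin{equation}\label{eq:F}
F(a|s)=\frac1{L+2}\Big(1+\phi(f(a|s))+2^{-n}\sum_{o\,:\,o_j\neq s_j\ \forall j}h_o(a|s)\Big).
\end{equation}
This lies in $[0,1]$. The score of any strategy for $F$ is $(1+\mu)/(L+2)$, where $\mu$ is the mean over $o$ of its score in the subgame $o$ with payoff $\phi(f)+h_o$. So the honest strategy is optimal. A deficit $\eps$ for $F$ is a deficit $(L+2)\eps$ for $\mu$, and lemma \ref{teo:round} gives part 2 of the theorem. \qed

\end{document}
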